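\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]{\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\US}{\widetilde{\mathbb{S}}}
\newcommand{\cat}{\mathrm{CAT}(0)}
\newcommand{\s}{\mathrm{Sep}}
\newcommand{\out}{\mathsf{Out}}
\newcommand{\aut}{\mathsf{Aut}}
\newcommand{\unt}{\mathcal{U}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Norm}{\mathrm{Norm}}
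\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\var}{\mathrm{var}}
\newcommand{\gen}[1]{\langle #1\rangle}

\title{Thin cuts and spatial cube complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the vertices of the spine of untwisted outer space of a right-angled Artin group by conditions on their hyperplanes alone. We deduce that the spine is a classifying space for proper actions of the whole untwisted group, which proves a conjecture of Bregman, Charney, and Vogtmann. The spine is also an equivariant deformation retract of the complex of all coarse-median-preserving cubulations. Finally, we show that every finite group of outer automorphisms, twisted or not, fixes a point of the full outer space.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a finite simple graph with non-empty vertex set $V$, and let $G=A_\Gamma$ be its right-angled Artin group. Charney, Stambaugh, and Vogtmann (\cite{CSV}) built a contractible complex $K_\Gamma$, the \emph{spine of untwisted outer space}, on which the untwisted subgroup $\unt(G)\leq\out(G)$ acts properly and cocompactly. Bregman, Charney, and Vogtmann (\cite{BCV}) enlarged it to a space $\mathcal O_\Gamma$ with an action of all of $\out(G)$. Abgrall (\cite{Abg}) then identified $K_\Gamma$ with the complex of \emph{cospatial untwisted} actions of $G$ on $\cat$ cube complexes, ordered by hyperplane collapses.

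Abgrall's theorem leaves two questions open. To recognize a vertex of $K_\Gamma$, one must still produce collapses onto the Salvetti complex and compare coarse medians, so one may ask for an intrinsic criterion. One may also ask what happens when the word ``cospatial'' is dropped altogether.

The second question is tied to finite subgroups. For free groups, their fixed sets in the spine are non-empty (\cite{Cul}) and contractible (\cite{KV}, \cite{Whi}). For general $G$, the known results concern the subgroup $\unt^0(G)\leq\unt(G)$ generated by inversions and Whitehead automorphisms. Hensel and Kielak (\cite{HK}) realized its finite subgroups on cube complexes. Bregman, Charney, and Vogtmann (\cite{BCVfinite}) proved that these subgroups fix points of $K_\Gamma$, and conjectured that the fixed sets are contractible. They left open the existence of fixed points when graph automorphisms or twists are allowed.

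\bigskip

We answer both questions, starting from the following definition. It assumes neither properness nor cocompactness.

\begin{defi}\label{admissible}
Let $G$ act on a $\cat$ cube complex $Z$ with finitely many orbits of hyperplanes and no hyperplane inversions. For a co-oriented hyperplane $H$ and $g\in G$, let $\chi_H(g)$ be the algebraic number of translates of $H$ crossed by a path from a vertex $z$ to $gz$. The action is \emph{admissible} if the following hold.
\begin{itemize}
\item[(A1)] The stabilizer of each hyperplane $H$ is conjugate to $A_{\lk(v)}$ for some $v\in V$. We call $\lk(v)$ the \emph{type} of $H$.
\item[(A2)] If $H$ and $K$ are transverse, some element of $\Stab(H)$ maps a halfspace of $K$ properly into itself.
\item[(A3)] Let $L$ be the link of a vertex and $V_L=\{u\in V\mid\lk(u)=L\}$. The vectors $[H]=(\chi_H(u))_{u\in V_L}$, for $H$ of type $L$, are non-zero and span $\RR^{V_L}$.
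\end{itemize}
\end{defi}

\begin{customthm}{\ref{intrinsic}}
Admissible actions are free, cocompact and untwisted. The vertices of $K_\Gamma$ are exactly the admissible actions whose quotient has no redundant pair of hyperplanes.
\end{customthm}

Let $\mathcal Q_\Gamma$ be the simplicial complex of the poset of \emph{all} free cocompact untwisted actions of $G$ on $\cat$ cube complexes, up to equivariant isomorphism, ordered by equivariant collapses. Our main result is the following.

\begin{customthm}{\ref{main}}
For every finite subgroup $F\leq\unt(G)$, the fixed sets $K_\Gamma^F$ and $\mathcal Q_\Gamma^F$ are non-empty and contractible. Hence $K_\Gamma$ is a cocompact classifying space for proper actions of $\unt(G)$, and an equivariant deformation retract of $\mathcal Q_\Gamma$.
\end{customthm}

Restricting to $\unt^0(G)$ gives the conjecture of \cite{BCVfinite}. It also follows that $\unt(G)$ has finitely many conjugacy classes of finite subgroups, and that their centralizers act properly and cocompactly on contractible complexes. For trivial $F$, we get a proof of the contractibility of $K_\Gamma$ without peak reduction. The method reaches twists as well.

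\begin{customthm}{\ref{twisted}}
Every finite subgroup of $\out(G)$ fixes a point of $\mathcal O_\Gamma$. Every group containing $G$ as a normal subgroup of finite index acts properly and cocompactly on a $\cat$ space.
\end{customthm}

It is asked in \cite{BCV} whether $\mathcal O_\Gamma$ is a classifying space for proper actions of $\out(G)$. Theorem~\ref{twisted} settles only the existence of fixed points: we do not prove that the fixed sets in $\mathcal O_\Gamma$ are contractible.

Our main tool is adapted from the thin cuts of Dicks and Dunwoody (\cite{DD}, Chapter~II), which are nested by submodularity. Here cuts are taken relative to varying parabolic subgroups, thinness is measured in cohomology, and the weights range over a simplex. The common refinements used for $\mathcal Q_\Gamma$ follow the idea of Guirardel's core (\cite{Gui}) and rely on a result of Fioravanti (\cite{Fio}).

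\bigskip

Section~2 gathers background, and Section~3 introduces cuts and their classes. Section~4 characterizes spatial cube complexes. In Section~5 we show that thin cuts are nested, and in Section~6 we prove the main theorem. Section~7 deals with twists.

\section{Background}

\subsection{Parabolic subgroups}

Links and stars are subsets of $V$. For $\Lambda\subseteq V$, let $A_\Lambda=\gen\Lambda$ and $\Lambda^\perp=\{u\in V\mid\Lambda\subseteq\lk(u)\}$. The conjugates of $A_\Lambda$ are the \emph{parabolic subgroups of type $\Lambda$}. The following facts are standard (see \cite{Ser}, \cite{AM}).
\begin{itemize}
\item Parabolic subgroups are closed under intersection. If $P$ is parabolic and $g^n\in P$ with $n\neq0$, then $g\in P$. In particular, $P$ has finite index in no larger subgroup.
\item A parabolic subgroup contained in $A_\Lambda$ is conjugate in $A_\Lambda$ to some $A_{\Lambda'}$ with $\Lambda'\subseteq\Lambda$.
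\item The normalizer $\Norm(A_\Lambda)$ is $A_\Lambda\times A_{\Lambda^\perp}$. The centralizer $C(A_\Lambda)$ is generated by the $u\in V$ with $\Lambda\subseteq\st(u)$.
\item $G$ is torsion-free and residually finite, hence Hopfian.
\end{itemize}
For $P=gA_\Lambda g^{-1}$, put $P^\perp=gA_{\Lambda^\perp}g^{-1}$. This operation reverses inclusions. A \emph{letter} is a conjugate $a$ of an element of $V$, and we write $a^\perp=\gen a^\perp$. Then $C(a)=\gen a\times a^\perp$, and a parabolic subgroup of $C(a)$ not containing $a$ lies in $a^\perp$.

A vertex $w$, or a letter conjugate to it, is \emph{twist-dominant} if $\st(u)\subseteq\st(w)$ for some $u\neq w$. In that case $\lk(w)^\perp=\{w\}$.

\begin{defi}
Let $D$ be either empty (the \emph{untwisted setting}) or the set of all twist-dominant vertices (the \emph{twisted setting}, needed only for Section~7). For a letter $a$ conjugate to $v$, put $P_a=a^\perp$ if $v\notin D$, and $P_a=C(a)$ if $v\in D$. We call $P_a$ a \emph{link subgroup} or a \emph{star subgroup} accordingly, and we call $a$ a \emph{pole} of $P_a$. Let $\PP$ be the set of all these subgroups. Write $\Lambda(v)$ for the type of $P_v$, and $V_\Lambda=\{v\mid\Lambda(v)=\Lambda\}$.
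\end{defi}

A star of $\Gamma$ is never a link, and $V_\Lambda$ consists of all vertices with link $\Lambda$, or of all vertices with star $\Lambda$. The poles of a link subgroup $P$ lie in $P^\perp$, outside $P$. A star subgroup is its own normalizer and its poles are central in it.

Let $P\neq Q$ in $\PP$ have poles $a,c$. Since $a\neq c$, the above facts give
\[a\in Q\iff[a,c]=1\iff c\in P.\]
These conditions therefore do not depend on the poles. When they hold, we say that $P$ and $Q$ are \emph{orthogonal}. No subgroup is orthogonal to itself.

\begin{lm}\label{orth}
Let $P,Q\in\PP$.
\begin{enumerate}
\item If $P,Q$ are orthogonal link subgroups, then $P^\perp\subseteq Q$ and $P\not\subseteq Q$.
\item If $P\subsetneq Q$ and $P$ is a star subgroup, then $P$ and $Q$ are orthogonal.
\item If $c$ is a twist-dominant letter and $c^\perp\subseteq P$, then $c$ commutes with the poles of $P$.
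\end{enumerate}
\end{lm}
\begin{proof}
(1) A pole $c$ of $Q$ lies in $P\setminus Q$, so $P^\perp\subseteq c^\perp=Q$. (2) The poles of $P$ lie in $Q$. (3) There is a letter $d\in c^\perp$ with $C(d)\subseteq C(c)$, and the poles of $P$ commute with $d$.
\end{proof}

The group $\aut(G)$ is generated by inversions, graph automorphisms, partial conjugations, and transvections $u\mapsto ux$ with $\lk(u)\subseteq\st(x)$ (\cite{Lau}, \cite{Ser}). Such a transvection is a \emph{twist} if $u$ and $x$ are adjacent. The remaining generators generate the \emph{untwisted} automorphisms, whose image in $\out(G)$ is $\unt(G)$.

\begin{lm}\label{invariance}
The families of link subgroups and of star subgroups are preserved by untwisted automorphisms in the untwisted setting, and by all automorphisms in the twisted setting.
\end{lm}
\begin{proof}
This is clear for inversions and graph automorphisms. Let $\Lambda=\Lambda(v)$. A partial conjugation by $x$ preserves $A_\Lambda$ if $x\in\st(v)$. Otherwise $\Lambda\setminus\st(x)$ lies in the component of $v$ in $\Gamma\setminus\st(x)$, so $A_\Lambda$ is fixed or conjugated by $x$.

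For a transvection $u\mapsto ux$ with $u\in\Lambda$, we check that $x\in\Lambda$. If $u\in\lk(v)$, then $x\in\st(v)$. Moreover $x=v$ only occurs for a twist with $v$ twist-dominant, and then $\Lambda=\st(v)$. If $u=v\in D$, take $y\neq v$ with $\st(y)\subseteq\st(v)$. Then $y\in\st(x)$, so $x\in\st(y)\subseteq\Lambda$.
\end{proof}

\begin{lm}\label{extension}
For every finite $F\leq\out(G)$, there is a group $\hG$ containing $G$ as a normal subgroup of finite index, whose action by conjugation has image $F$ in $\out(G)$.
\end{lm}
\begin{proof}
Let $\widetilde F\leq\aut(G)$ be the preimage of $F$, and let $C$ be the center of $G$. Averaging a retraction $G\to C$ over $F$ gives an $\widetilde F$-equivariant homomorphism $G\to C\otimes\QQ$ extending the identity of $C$. Its kernel $G_0$ is $\widetilde F$-invariant and meets $C$ trivially, and $G_0C$ has finite index in $G$. Take for $\hG$ the quotient of $G\rtimes\widetilde F$ by the normal subgroup $\{(g^{-1},\mathrm{ad}_g)\mid g\in G_0\}$.
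\end{proof}

\subsection{Spatial cube complexes}

We follow the conventions of \cite{Abg}. Actions on cube complexes are combinatorial, and $\US$ is the universal cover of the Salvetti complex, with vertex set $G$. The set of hyperplanes separating $A$ from $B$ is $\s(A\mid B)$, where a hyperplane $H$ stands for its carrier $\kappa(H)$. The \emph{collapse} of an invariant family $\mathfrak H$ of hyperplanes is the map to the cube complex dual to the remaining ones. These keep their stabilizers and their relative positions. The collapse is \emph{strong} if $H\in\mathfrak H$ and $\s(H\mid gH)\subseteq\mathfrak H$ imply $gH=H$.

Two hyperplanes of a locally $\cat$ cube complex form a \emph{redundant pair} if they arise from subdividing another such complex along one hyperplane. Collapsing either of them gives the same marked complex, and the pair stays redundant when other hyperplanes are collapsed (\cite{Abg}, Remark~5.2).

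\begin{defi}[\cite{Abg}]
A free cocompact action of $G$ on a $\cat$ cube complex $Z$ is:
\begin{itemize}
\item \emph{Salvetti-like} if $Z/G$ is isomorphic to the Salvetti complex;
\item \emph{cospatial} if $Z/G$ has no redundant pair and each hyperplane survives in some strong collapse with Salvetti-like range;
\item \emph{untwisted} if, for a vertex $z$, the distance between $\mu_{\US}(g_1,g_2,g_3)z$ and $\mu_Z(g_1z,g_2z,g_3z)$ is bounded over all $g_1,g_2,g_3\in G$, where $\mu$ denotes the median.
\end{itemize}
\end{defi}

\begin{thm}[\cite{Abg}, Theorem~5.14 and its proof]\label{abgrall}
The spine $K_\Gamma$ is $\unt(G)$-equivariantly isomorphic to the complex of the poset of cospatial untwisted actions, up to equivariant isomorphism, ordered by equivariant collapses. A Salvetti-like range of a strong collapse of such an action is $\US$, with the standard action precomposed by an untwisted automorphism.
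\end{thm}

We write $Y\leq Z$ when $Y$ is a collapse of $Z$.

\section{Cuts and their classes}

Let $\Omega$ be a connected graph on which $G$ acts freely with finite quotient. We identify $\Omega$ with its vertex set.

\begin{defi}
Let $P$ be parabolic. A \emph{$P$-function} is a map $f\colon\Omega\to\RR$ whose coboundary $df$ is $P$-invariant and supported on finitely many $P$-orbits of edges. Then $f(px)=f(x)+\rho_f(p)$ for a homomorphism $\rho_f\colon P\to\RR$. If $\rho_f=0$, then $f$ takes finitely many values.

A \emph{cut over $P$} is a $P$-invariant subset $h\subseteq\Omega$ whose indicator $1_h$ is a $P$-function. We often write $h$ for $1_h$. Its complement is $h^*$, and $\delta h$ is the set of edges between $h$ and $h^*$. If $h\neq\varnothing,\Omega$, then $P$ has finite index in $\Stab(h)$, so $P=\Stab(h)$. Two cuts $h,k$ are \emph{nested} if one of the four \emph{corners} $h\cap k$, $h\cap k^*$, $h^*\cap k$, $h^*\cap k^*$ is empty.

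Put $gf=f\circ g^{-1}$. For a parabolic subgroup $N\supseteq P$, let $\Ind^Nf$ be an $N$-function whose coboundary is the locally finite sum $\sum_{g\in N/P}d(gf)$. For any vertex $z$ and $u\in N$,
\begin{equation}\label{period}
\rho_{\Ind^Nf}(u)=\sum_{g\in P\backslash N}\big(f(guz)-f(gz)\big).
\end{equation}
Let $\chi_f=\rho_{\Ind^Gf}$. For $P\in\PP$, the \emph{class} $[f]$ is the restriction of $\chi_f$ to $C(P)$.
\end{defi}

\begin{lm}\label{ends}
Let $f$ be a $P$-function and let $a\notin P$ be a letter.
\begin{enumerate}
\item As $n\to\pm\infty$, the sequence $f(a^nz)$ is eventually constant. Its limit $f(a^{\pm\infty})$ does not depend on $z$.
\item $\rho_f$ vanishes on $P\cap a^\perp$.
\item Given $z$, for all $q\in a^\perp$ outside finitely many cosets of $P\cap a^\perp$, the function $f$ is constant on $q\gen az$, equal to $f(a^{+\infty})$.
\end{enumerate}
\end{lm}
\begin{proof}
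The vertices $a^nz$ lie in distinct $P$-orbits. So for any finite path $\gamma$, the path $a^n\gamma$ avoids the support of $df$ when $|n|$ is large. This gives (1). For $q\in a^\perp$ we have $f(qa^nz)=f(a^nqz)\to f(a^{+\infty})$, which gives (2).

Let $\gamma$ join $z$ to $az$. The conclusion of (3) holds for $q$ unless some edge $qa^ne$, with $e$ in $\gamma$, is in the support of $df$. If $qa^ne$ and $q'a^{n'}e$ are in the same $P$-orbit, then $q'q^{-1}a^{n'-n}\in P\cap C(a)\subseteq a^\perp$, so $q'q^{-1}\in P$. There are finitely many edges $e$ and finitely many orbits in the support, so (3) follows.
\end{proof}

The \emph{shift} of a letter $a$ is $s_f(a)=\rho_f(a)$ if $a\in P$, and $s_f(a)=f(a^{+\infty})-f(a^{-\infty})$ otherwise. We have
\begin{equation}\label{shift}
s_f(a)\neq0\ \Longrightarrow\ a^\perp\subseteq P.
\end{equation}
Indeed, if $a\notin P$, then $P\cap a^\perp$ has finite index in $a^\perp$ by (3). If $a\in P$, a letter in $a^\perp\setminus P$ would force $\rho_f(a)=0$ by (2). Note also that (2), applied to a pole, gives $\rho_f=0$ whenever $P$ is a link subgroup.

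\begin{lm}\label{class}
Let $P=A_\Lambda\in\PP$, let $f$ be a $P$-function, and let $N=A_{\Lambda'}$ contain $\Norm(P)$. Let $u\in\Lambda'$.
\begin{enumerate}
\item $\rho_{\Ind^Nf}(u)=0$ unless $\lk(u)\subseteq\Lambda$.
\item If $u\in V_\Lambda$, then $\rho_{\Ind^Nf}(u)=\chi_f(u)$, and this number is a sum of shifts of poles of $P$.
\item The class $[f]$ can be identified with $(\chi_f(v))_{v\in V_\Lambda}\in\RR^{V_\Lambda}$. The classes of integer-valued $P$-functions span $\RR^{V_\Lambda}$.
\end{enumerate}
\end{lm}
\begin{proof}
Grouping the terms of \eqref{period} gives $\sum_{g\in P\backslash N/\gen u}s_f(gug^{-1})$, so (1) follows from \eqref{shift}.

Suppose that $u\in V_\Lambda$ and that $a=gug^{-1}$ has non-zero shift. Then $a^\perp\subseteq P$. If $P$ is a star subgroup, also $a\in P$ by Lemma~\ref{orth}(3). So $P_a\subseteq P$ in both cases, with equality since the types agree. Thus $a$ is a pole of $P$ and $g\in\Norm(P)$, which gives (2).

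A generator $u$ of $C(P)$ with $\lk(u)\subseteq\Lambda$ belongs to $V_\Lambda$, whence the identification in (3). For $v\in V_\Lambda$, pull back the halfspace of $\US$ containing $v$ but not $1$ by an equivariant map $\Omega\to G$. This gives a cut $h$ over $A_{\lk(v)}$, and $\chi_h$ is the exponent sum of $v$. The $P$-function $\Ind^Ph$ has the same $\chi$.
\end{proof}

If $P$ is a star subgroup, taking $N=P$ shows that $[f]$ is the restriction of $\rho_f$ to the poles.

\begin{lm}\label{dichotomy}
Let $P,Q\in\PP$ be distinct, and let $R=P\cap Q$.
\begin{enumerate}
\item If $P,Q$ are not orthogonal and $f$ is a $P$-function, then $\rho_f(R)=0$. Moreover, there is a number $f(Q)$, linear in $f$, such that on each $Q$-orbit $f$ equals $f(Q)$ outside finitely many $R$-orbits.
\item If $P,Q$ are orthogonal link subgroups, cuts $h,k$ over $P,Q$ with non-zero classes are not nested.
\end{enumerate}
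\end{lm}
\begin{proof}
(1) A pole $c$ of $Q$ is not in $P$, and $R=P\cap c^\perp$. Put $f(Q)=f(c^{+\infty})$. If $Q=c^\perp$, apply Lemma~\ref{ends}. If $Q=C(c)$, then $s_f(c)=0$ by \eqref{shift} and Lemma~\ref{orth}(3). So each exceptional line $q\gen cz$ in Lemma~\ref{ends}(3) contains only finitely many points where $f\neq f(Q)$.

(2) Take poles $a$ of $P$ and $c$ of $Q$ with non-zero shifts on $h$ and $k$. They commute, $a$ preserves $k$, and $c$ preserves $h$. For $n$ large, the vertices $a^{\pm n}c^{\pm n}z$ lie in the four corners.
\end{proof}

\section{Spatial cube complexes}

In this section we work in the untwisted setting. Suppose that $G\curvearrowright Z$ is as in Definition~\ref{admissible} and satisfies (A1) and (A3). Pulling back a halfspace of $H$ by an equivariant map $\Omega\to Z^{(0)}$ gives a cut $h$ over $\Stab(H)$, with $\chi_h=\chi_H$ and $[h]=[H]$. Since classes are restrictions to centralizers, Lemma~\ref{invariance} shows that admissibility is invariant under $\unt(G)$.

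\begin{lm}\label{transverse}
Given \textup{(A1)} and \textup{(A3)}, condition \textup{(A2)} holds if and only if transverse hyperplanes have orthogonal stabilizers. In an admissible action, two hyperplanes are transverse if and only if their stabilizers are orthogonal.
\end{lm}
\begin{proof}
Let $H,K$ be transverse, with stabilizers $P,Q$, and let $k$ be a halfspace of $K$. If $g\in P$ and $gk\subsetneq k$, then no non-trivial power of $g$ is in $Q$, and $g^nz\in k$, $g^{-n}z\notin k$ for large $n$. By Lemma~\ref{dichotomy}(1), $P$ and $Q$ are orthogonal.

Conversely, suppose that transverse hyperplanes have orthogonal stabilizers. Some pole $c\in P$ of $Q$ has non-zero shift on $k$. The hyperplanes $K\neq cK$ both have stabilizer $Q$, so they are not transverse. As $k\cap ck$ and $k^*\cap ck^*$ are non-empty, one of $k,ck$ properly contains the other. The last statement follows from Lemma~\ref{dichotomy}(2).
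\end{proof}

\begin{lm}\label{parallel}
In an admissible action, let $H$ have stabilizer $P$, let $x$ be a vertex of $\kappa(H)$, and let $g\in P^\perp$. Then the stabilizer of each $K\in\s(x\mid gx)$ contains $P$.
\end{lm}
\begin{proof}
There are no inversions, so $g$ does not stabilize $K$. Both $H$ and $gH$ have stabilizer $P$, so by Lemmas~\ref{orth}(1) and \ref{transverse}, neither is transverse to $K$. Hence $K$ belongs to the finite $P$-invariant set $\{H,gH\}\cup\s(H\mid gH)$. Every element of $P$ thus has a positive power in the parabolic subgroup $\Stab(K)$, and so lies in it.
\end{proof}

\begin{pro}\label{basis}
Let $G\curvearrowright S$ be admissible. Assume that for each link $L$, the classes of the orbits of hyperplanes of type $L$ form a basis of $\RR^{V_L}$. Then there are $\varphi\in\aut(G)$ and a $\varphi$-equivariant isomorphism $S\to\US$ that sends hyperplanes of type $L$ to hyperplanes labelled in $V_L$.
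\end{pro}
\begin{proof}
We first show that the endpoints $x,y$ of any edge are in the same orbit, by downward induction on the type $L$ of the dual hyperplane $H$. We may assume that $\Stab(H)=P=A_L$.

The hyperplanes with stabilizer $P$ are pairwise non-transverse, so they are dual to a tree $T$. Since $\Norm(P)=P\times P^\perp$, the edges of the graph $\Theta=T/P^\perp$ correspond bijectively to the $G$-orbits of hyperplanes of type $L$. For $u\in V_L\subseteq P^\perp$, the hyperplanes of type $L$ in $\s(x\mid ux)$ have stabilizer $P$ by Lemma~\ref{parallel}. So the numbers $\chi_K(u)$, for $K$ of type $L$, are the coefficients of a $1$-cycle of $\Theta$. By assumption these cycles span all $1$-chains. Hence every edge of $\Theta$ is a loop, and $\Theta$ has one vertex.

There is thus $g\in P^\perp$ such that no hyperplane with stabilizer $P$ separates $y$ from $gx$. Since $\s(y\mid gx)\subseteq\{H\}\cup\s(x\mid gx)$, all hyperplanes in $\s(y\mid gx)$ have type strictly larger than $L$. By induction, $y$ and $gx$ are in the same orbit. So $G$ is transitive on vertices.

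Now co-orient the orbits of type $L$ and label them bijectively by $V_L$. Transverse hyperplanes get adjacent labels. As in \cite{HW}, reading labels along paths from a base vertex $x_0$ defines a map $\psi\colon S^{(0)}\to G$. It is equivariant for the homomorphism $\varphi(g)=\psi(gx_0)$. By transitivity $\psi$ has image $\varphi(G)$, and an edge labelled $v$ shows that $v\in\varphi(G)$. So $\varphi$ is onto, hence an automorphism, and $\psi$ is bijective. It maps edges to edges, and reaches every edge of $\US$ by equivariance. An isomorphism of $1$-skeleta extends to the $\cat$ cube complexes.
\end{proof}

\begin{thm}\label{intrinsic}
Admissible actions are free, cocompact and untwisted. The vertices of $K_\Gamma$ are exactly the admissible actions whose quotient has no redundant pair of hyperplanes.
\end{thm}
\begin{proof}
Let $Z$ be admissible. For each link $L$, choose orbits of type $L$ whose classes form a basis. Let $c\colon Z\to S$ collapse the family $\mathfrak H$ of all other hyperplanes. By Proposition~\ref{basis}, $S$ is Salvetti-like, so $G$ acts freely on $Z$. We identify $S$ with $\US$ through $\psi$.

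\emph{The collapse is strong.} Let $H\in\mathfrak H$ have stabilizer $P$ of type $L$. The edges of $c(\kappa(H))$ are dual to hyperplanes transverse to $H$, so their labels are in $L$. Its vertices therefore lie in one coset $yA_L$, and $\varphi(P)\subseteq yA_Ly^{-1}$. But $P$ is also the stabilizer of a hyperplane of $S$ with label in $V_L$, so $\varphi(P)$ has type $L$ and the inclusion is an equality. Thus the vertices of $c(\kappa(H))$ form a single $P$-orbit. If $\s(H\mid gH)\subseteq\mathfrak H$, this orbit meets its $g$-translate, so $g\in P$.

\emph{The action is cocompact.} A vertex preimage of $c$ is convex. As $c$ is strong, it is crossed by at most one hyperplane of each orbit, so it is finite. Hence $Z$ is locally finite with finitely many orbits of vertices.

\emph{The action is untwisted} (compare \cite{FLS}). Pull back a halfspace of a hyperplane $H$ by $g\mapsto gz$. We get a cut $h$ of the $1$-skeleton of $\US$ over $P=\Stab(H)$. The edges of $\delta h$ lie in a convex $P$-cocompact subcomplex $B$, namely a cubical neighborhood of a coset of $A_L$. We can make these choices equivariantly, so that the vertices of $B$ are mapped within a uniform distance $r$ of $\kappa(H)$. The set $h\cup B^{(0)}$ is convex, because a path can leave and re-enter it only through $B$.

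Let $m=\mu_{\US}(g_1,g_2,g_3)$, and let $H$ separate $mz$ from $\mu_Z(g_1z,g_2z,g_3z)$. Choose the halfspace containing the latter point. Two of the $g_i$ lie in $h$ and $m$ does not, so $m\in B$. Thus $\kappa(H)$ is within distance $r$ of $mz$, which bounds the number of such $H$.

Each hyperplane has non-zero class, so it belongs to some choice of bases. Hence $Z$ is cospatial if $Z/G$ has no redundant pair.

Conversely, let $Z$ be cospatial and untwisted. The standard action on $\US$ satisfies (A1) and (A3) and has no inversions. So by Theorem~\ref{abgrall}, the same holds for each Salvetti-like range of a strong collapse of $Z$. Every hyperplane survives in one of them, so it holds for $Z$.

For (A2), let $H,K$ be transverse, and let $e\subseteq\kappa(H)$ be an edge dual to $K$. Take a strong collapse $c$ with Salvetti-like range in which $K$ survives. The edge $c(e)$ joins a vertex $s$ to $gs$ for some $g\in G$, and $g$ maps a halfspace of $K$ properly into itself. If $H$ survives, then $gH=H$, as one sees in $\US$. Otherwise, $c(\kappa(H))$ and its $g$-translate share the vertex $gs$, so $gH=H$ because $c$ is strong.
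\end{proof}

\begin{lm}\label{reduction}
Let $Z$ be admissible. Repeatedly collapsing one member of a redundant pair yields the greatest vertex $\overline Z$ of $K_\Gamma$ with $\overline Z\leq Z$. In particular, $Z\mapsto\overline Z$ is order-preserving and $\unt(G)$-equivariant.
\end{lm}
\begin{proof}
The members of a redundant pair have the same type and, up to sign, the same class. Collapsing one of them therefore preserves admissibility, and the process ends at a vertex $\overline Z$. A collapse from $Z$ to a vertex $Y$ of $K_\Gamma$ must collapse a member of each redundant pair. So $Y$ is still a collapse of the result of the first step, and by induction $Y\leq\overline Z$.
\end{proof}

\begin{lm}\label{dual}
Let $\TT$ be a $G$-invariant family of cuts over link subgroups, closed under complement and with finitely many orbits. Assume that their classes are non-zero and span each $\RR^{V_L}$, and that cuts over non-orthogonal subgroups are nested. Then $(\Omega,\TT)$ is a discrete wallspace, and its dual cube complex $Z_\TT$ is admissible.
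\end{lm}
\begin{proof}
Each edge lies in $\delta h$ for finitely many $h\in\TT$. There are no inversions, since $\chi_{gh}=\chi_h\neq-\chi_h=\chi_{h^*}$. Conditions (A1) and (A3) are given, and (A2) follows from Lemma~\ref{transverse}.
\end{proof}

\section{Thin cuts}

We work in either setting. Let $\hG$ contain $G$ as a normal subgroup of finite index and preserve $\PP$ by conjugation. Assume that the action on $\Omega$ extends to $\hG$.

Let $\omega\colon\Omega^2\to[0,\infty)$ be symmetric and $\hG$-invariant. For a $P$-function $f$, put
\[\|f\|_\omega=\sum\omega(x,y)\,|f(x)-f(y)|,\]
the sum running over $P$-orbits of unordered pairs. Write $|df|$ for this norm when $\omega$ is the indicator of the edges. If $\omega$ is the indicator of one $\hG$-orbit of pairs, joining these pairs by paths shows that $\|f\|_\omega$ is at most a fixed multiple of $|df|$. We can thus fix $\omega_0$, positive on all pairs of distinct vertices, with $\|f\|_{\omega_0}\leq\frac12|df|$ for all $P$ and $f$.

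\begin{defi}
A \emph{weight} is a sum $\omega=\omega_0+\omega_1$, where $\omega_1$ is symmetric, $\hG$-invariant, supported on edges, and at least $1$ on each edge. Let $P\in\PP$. An integer-valued $P$-function $f$ is \emph{thin} for $\omega$ if $[f]$ is not in the linear span of the classes of integer-valued $P$-functions of strictly smaller norm. We consider thin functions modulo constants.
\end{defi}

Thin functions have non-zero classes and are permuted by $\hG$. Over a link subgroup, $f$ is, up to a constant, a finite sum of cuts $\{f\geq s\}$ whose norms add up to $\|f\|$. So thin functions over link subgroups are cuts.

\begin{lm}\label{finite}
Given a bounded set of weights, there is a family $\mathcal F$ of functions, finite modulo $G$ and constants, with the following property. For each of these weights, the thin $P$-functions are the $P$-functions in $\mathcal F$ whose class is not in the span of the classes of $P$-functions in $\mathcal F$ of smaller norm. Moreover, the classes of thin $A_\Lambda$-functions span $\RR^{V_\Lambda}$.
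\end{lm}
\begin{proof}
As $G$ is finitely presented, there is $\ell$ such that filling in the loops of length at most $\ell$ makes $\Omega$ simply connected. Let $f$ be an integer-valued $P$-function. Partition the support of $df$ in $P\backslash\Omega$ into \emph{clusters}, using the equivalence relation generated by having lifts on a common loop of length at most $\ell$. The restriction of $df$ to a cluster sums to zero on all such loops, so it equals $df_1$ for an integer-valued $P$-function $f_1$. If there are other clusters, then $f_2=f-f_1$ is not constant and
\[\|f_1\|\leq\|f\|-\|f_2\|_{\omega_1}+\|f_2\|_{\omega_0}<\|f\|.\]

By Lemma~\ref{class}(3), there is $B$ such that, for all our weights, the classes of integer-valued functions of norm at most $B$ span. Let $\mathcal F$ consist of the integer-valued functions with non-zero class, a single cluster, and $|df|\leq B$. If $\|f\|\leq B$ and $f\notin\mathcal F$, then $[f]$ is a sum of classes of members of $\mathcal F$ of smaller norm. This gives the description of thin functions.

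For $f\in\mathcal F$ over $P=A_\Lambda$, the support of $df$ has bounded diameter in $P\backslash\Omega$. Fix paths from $z$ to $uz$ for $u\in V_\Lambda$. By Lemma~\ref{class}(2) and \eqref{period} with $N=\Norm(P)$, the support meets a $\Norm(P)$-translate of one of them. So $\mathcal F$ is finite modulo $G$ and constants. Finally, by induction on the norm, the class of each member of $\mathcal F$ is in the span of the thin classes.
\end{proof}

A \emph{side} of $f$ is a set $\{f\geq s\}$ or $\{f\leq s\}$. Let $R\subseteq P$ be parabolic. For $R$-invariant sets $b,b'$, let $\omega(b,b')$ be the sum of $\omega$ over the $R$-orbits in $b\times b'$. If $h$ is $R$-invariant and $b\subseteq h$ is a cut over $R$, put
\[\var(h,b)=\omega(b,h\setminus b)-\omega(b,h^*).\]
When $R=P$ and $h$ is a cut, this equals $\|h\setminus b\|-\|h\|$.

\begin{lm}\label{variation}
Let $f$ be a thin $P$-function, let $R\subsetneq P$ be parabolic, and let $h$ be an $R$-invariant side of $f$. Let $b\subseteq h$ be a cut over $R$ that meets each $P$-orbit in finitely many $R$-orbits. Then $\var(h,b)\geq0$.
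\end{lm}
\begin{proof}
We may assume that $h=\{f\geq s\}$. The function $m=\sum_{p\in P/R}1_{pb}$ is finite by assumption. It is a $P$-invariant $P$-function, hence bounded. For $j\geq1$, put $b_j=\{m\geq j\}$ and $f_j=f-1_{b_j}$.

We claim that $[b_j]=0$. This is clear if $P$ is a star subgroup, since $b_j$ is $P$-invariant. Otherwise, let $a$ be a pole of $P$. For $n$ large, a path from $a^nz$ to $a^{n+1}z$ avoids $P\cdot\delta b$. So the finite set $\{pR\mid a^nz\in pb\}$ is eventually constant. If it contains some $pR$, then $a^np^{-1}z\in b$ for large $n$. By Lemma~\ref{ends}(1), the same then holds for every $p\in P$, which is absurd as $P/R$ is infinite. So $m(a^{+\infty})=0$, and likewise $m(a^{-\infty})=0$. The claim follows from Lemma~\ref{class}(2). Thus $[f_j]=[f]$, and $\|f_j\|\geq\|f\|$ by thinness.

For a pair of vertices $x,y$, we have
\[\sum_{j\geq1}\big(|f_j(x)-f_j(y)|-|f(x)-f(y)|\big)=\begin{cases}m(y)-m(x)&\text{if }f(x)>f(y),\\|m(y)-m(x)|&\text{if }f(x)=f(y).\end{cases}\]
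This is at most the sum, over the translates $pb$ containing exactly one of $x,y$, of $+1$ if the other vertex is in $ph$ and $-1$ if it is not. Summing against $\omega$ over $P$-orbits of pairs gives $0\leq\sum_j(\|f_j\|-\|f\|)\leq\var(h,b)$. All sums converge absolutely, because $\omega(b,b^*)<\infty$.
\end{proof}

\begin{pro}\label{nested}
Let $f,f'$ be thin functions over non-orthogonal subgroups $P,Q\in\PP$.
\begin{enumerate}
\item If neither of $P,Q$ contains the other, every vertex $x$ satisfies $f(x)=f(Q)$ or $f'(x)=f'(P)$.
\item If $P\subsetneq Q$, then $f$ is a cut and $f'$ is constant on $\{f\neq f(Q)\}$.
\item If $P=Q$ is a link subgroup, the cuts $f,f'$ are nested.
\end{enumerate}
In particular, thin cuts over non-orthogonal link subgroups are nested.
\end{pro}
\begin{proof}
Let $R=P\cap Q$. In all three cases, the sides of $f$ and $f'$ are $R$-invariant. Call a set \emph{far from $P$} if it meets each $P$-orbit in finitely many $R$-orbits, and define \emph{far from $Q$} likewise.

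If $R\neq P$, no non-empty side of $f$ is far from $P$. Indeed, if $P$ is a link subgroup, the side contains a whole $P$-orbit. If $P$ is a star subgroup, it contains a ray $\{a^{\pm n}z\mid n\geq n_0\}$ for a pole $a$ with $\rho_f(a)\neq0$, while $\rho_f(R)=0$. The same applies to $f'$ if $R\neq Q$.

Let $h$ be a side of $f$ far from $Q$, and $k$ a side of $f'$ far from $P$. Put $b=h\cap k$. An edge of $\delta b$ is in the support of $df$ with an endpoint in $k$, or in the support of $df'$ with an endpoint in $h$. So $b$ is a cut over $R$, and it is far from both $P$ and $Q$. Expanding the definition gives
\begin{equation}\label{uncross}
\var(h,b)+\var(k,b)=-2\,\omega(h\cap k,\,h^*\cap k^*).
\end{equation}
This is negative when both corners are non-empty.

(1) If $x$ is a counterexample, choose sides $h,k$ containing $x$ on which $f\neq f(Q)$ and $f'\neq f'(P)$ respectively. By Lemma~\ref{dichotomy}, they are far from $Q$ and $P$ respectively. The side $h^*$ is non-empty, so it is not far from $P$, and it meets $k^*$. Then \eqref{uncross} contradicts Lemma~\ref{variation}.

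(2) By Lemma~\ref{orth}(2), $P$ is a link subgroup. We may assume that $f=1_h$ with $h=\{f\neq f(Q)\}$, which is far from $Q$. Every set is far from $P$. If $f'$ is not constant on $h$, there is a side $k$ of $f'$ such that $k$ and $k^*$ both meet $h$. Neither is far from $Q$, so both also meet $h^*$. Apply \eqref{uncross} to $k$ and to $k^*$, and Lemma~\ref{variation} to $f'$. We get $\|h\cap k^*\|<\|h\|$ and $\|h\cap k\|<\|h\|$. As $[h]=[h\cap k]+[h\cap k^*]$, this contradicts thinness.

(3) Write $h,k$ for the two cuts, with $\|h\|\leq\|k\|$, and suppose that no corner is empty. By \eqref{uncross}, the norms of two opposite corners add up to less than $\|h\|+\|k\|$. As $k$ is thin, each of $k$ and $k^*$ contains a corner of norm at least $\|k\|$. These two corners cannot be opposite, so they partition one side of $h$. The other two corners then have norm less than $\|h\|$ and partition the other side. This contradicts the thinness of $h$.
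\end{proof}

\section{Fixed points in the spine}

We return to the untwisted setting. The next lemma recognizes the halfspaces of an admissible action as cuts of minimal norm.

\begin{lm}\label{minimal}
Let $Z$ be admissible. Give each edge dual to a hyperplane of type $L$ the value $\lambda=1+|L|$, and let $P$ be a link subgroup. Among cuts of $Z^{(1)}$ over $P$ with non-zero class, the norm $\|\cdot\|_\lambda$ is minimized exactly by the halfspaces of the hyperplanes with stabilizer $P$.
\end{lm}
\begin{proof}
Let $L$ be the type of $P$, and let $H$ have stabilizer $P$. Let $\nu(H)$ be the number of $P$-orbits of edges dual to $H$. Consider the subgraph formed by the edges dual to hyperplanes whose stabilizer contains $P$. For $e$ dual to $H$, let $Z_e$ be the component of $e$ in this subgraph.

Two edges dual to $H$ are separated by a hyperplane transverse to $H$, whose stabilizer does not contain $P$. So the $Z_e$ are pairwise disjoint, and $P$ permutes them freely. By Lemma~\ref{parallel}, each $Z_e$ contains a $P^\perp$-orbit of vertices.

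Let $h$ be a cut over $P$ with non-zero class. Some pole of $P$ has non-zero shift on $h$, so each $Z_e$ contains an edge of $\delta h$. Hence $\|h\|_\lambda\geq(1+|L|)\nu(H)$. Applying this to halfspaces shows that $\nu=\nu(H)$ does not depend on $H$, and that halfspaces attain the bound.

If $h$ attains it, then $\delta h$ consists of $\nu$ orbits of edges, all dual to hyperplanes with stabilizer $P$. No two such edges span a square, and every square contains an even number of edges of $\delta h$. So $\delta h$ is a union of hyperplanes, each contributing $\nu$ orbits. It is therefore a single hyperplane.
\end{proof}

\begin{lm}\label{restrict}
Let $\TT$ be as in Lemma~\ref{dual}, and let $Z$ be an admissible action whose $1$-skeleton is a $G$-invariant subgraph of $\Omega$. If every cut of $\TT$ restricts to a halfspace of $Z$, then $\overline{Z_\TT}\leq Z$.
\end{lm}
\begin{proof}
Restriction preserves stabilizers, complements and inclusions. By Lemma~\ref{transverse}, it also preserves transversality. If it is injective, it therefore identifies $Z_\TT$ with a collapse of $Z$.

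Otherwise, two cuts $h\neq k$ have the same restriction. They have the same stabilizer, so they are nested, say $h\subsetneq k$. We may assume that no member of $\TT$ lies strictly between them. Their hyperplanes $H,K$ in $Z_\TT$ lie in distinct orbits, because an element sending $H$ to $K$ would stabilize the hyperplane bounding the common restriction. They are transverse to the same hyperplanes.

No member of $\TT$ lies in $k\setminus h$, since its restriction would be empty. So every other hyperplane not transverse to $H$ and $K$ has a halfspace contained in $h$ or in $k^*$. It follows that every vertex between $H$ and $K$ is adjacent to both, and that its other edges are dual to hyperplanes transverse to both. Thus $H$ and $K$ project to a redundant pair. Removing the orbit of $K$ from $\TT$ does not change $\overline{Z_\TT}$, and we conclude by induction on the number of orbits.
\end{proof}

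\begin{thm}\label{main}
For every finite subgroup $F\leq\unt(G)$, the fixed sets $K_\Gamma^F$ and $\mathcal Q_\Gamma^F$ are non-empty and contractible. Hence $K_\Gamma$ is a cocompact classifying space for proper actions of $\unt(G)$, and an equivariant deformation retract of $\mathcal Q_\Gamma$.
\end{thm}
\begin{proof}
The actions preserve the order, so the fixed sets are spanned by the fixed vertices. Let $\hG$ be given by Lemma~\ref{extension}. For any $\Omega$ and $\omega$ as in Section~5, the thin cuts satisfy the assumptions of Lemma~\ref{dual}, by Lemma~\ref{finite} and Proposition~\ref{nested}. The action of $G$ on their dual complex $Z_\omega$ extends to $\hG$. So $\overline{Z_\omega}$ is a vertex of $K_\Gamma^F$. Taking for $\Omega$ a Cayley graph of $\hG$ shows that $K_\Gamma^F$ is non-empty.

Let $Y$ be the subcomplex spanned by vertices $Z_1,\dots,Z_r$ of $K_\Gamma^F$. We will show that the inclusion $Y\to K_\Gamma^F$ is null-homotopic, which implies that $K_\Gamma^F$ is contractible. View $Y$ as a subcomplex of the full simplex $\Delta$ on these vertices, with barycentric coordinates $t=(t_j)$.

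\emph{A simplex of weights.} Since $F$ fixes $Z_j$, every component of the induced complex $\hG\times_GZ_j$ is $G$-equivariantly isomorphic to $Z_j$. We call these components the \emph{copies} of $Z_j$. Form $\Omega$ from the $1$-skeleta of all copies of all the $Z_j$, adding finitely many $\hG$-orbits of edges to make it connected. Let $\lambda_j$ be the function of Lemma~\ref{minimal} on the copies of $Z_j$, extended by $0$. It is $\hG$-invariant. For a constant $M$ to be chosen, put
\[\omega'=\omega_0+1_{\text{edges}},\qquad\omega_t=\omega'+M\sum_jt_j\lambda_j\quad(t\in\Delta).\]

Let $\mathcal F$ be given by Lemma~\ref{finite} for these weights. The norms of its members are finitely many affine functions of $t$. Subdivide $\Delta$ into convex cells according to the order of these functions. The family of thin cuts is constant on each open cell, and can only grow when passing to a face. By Lemma~\ref{reduction}, $t\mapsto\overline{Z_{\omega_t}}$ is thus an order-reversing map from the poset of cells to the vertices of $K_\Gamma^F$. It induces a continuous map $\Phi\colon\Delta\to K_\Gamma^F$.

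\emph{The choice of $M$.} A cut of $\Omega$ restricts on each copy to a cut with the same class. By Lemma~\ref{minimal}, there are integers $n_j(P)$ such that every cut $h$ over $P$ with non-zero class has $\|h\|_{\lambda_j}\geq n_j(P)$. Equality holds exactly when $h$ restricts to a halfspace on every copy of $Z_j$, and otherwise $\|h\|_{\lambda_j}\geq n_j(P)+1$.

For each simplex $\sigma$ of $Y$, with least vertex $Z_i$, choose a $G$-equivariant map $\Omega\to Z_i^{(0)}$ that is a collapse on each copy of each vertex of $\sigma$. Pull back the halfspaces of $Z_i$ by this map. Let $B$ bound the $\omega'$-norms of the resulting cuts, over all $\sigma$, and take $M>rB$.

For $t\in\sigma$, the pulled-back cuts over $P$ have $\omega_t$-norm at most $B+M\sum_jt_jn_j(P)$, and their classes span. So all thin cuts over $P$ satisfy the same bound. Choose $j$ with $t_j\geq1/r$. Since $Mt_j>B$, every thin cut restricts to a halfspace on each copy of $Z_j$. Lemma~\ref{restrict} gives $\overline{Z_{\omega_t}}\leq Z_j\leq\max\sigma$.

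Thus $\Phi$ and the inclusion both map $\sigma$ into the subcomplex of $K_\Gamma^F$ spanned by the vertices $\leq\max\sigma$. These subcomplexes are cones and increase with $\sigma$. So the inclusion is homotopic to $\Phi|_Y$, which extends over $\Delta$. This proves that $K_\Gamma^F$ is contractible.

\emph{The complex $\mathcal Q_\Gamma$.} The set $\mathcal Q_\Gamma^F$ contains $K_\Gamma^F$. To prove it contractible, it suffices to find an upper bound in $\mathcal Q_\Gamma^F$ for any finite set of its vertices $Z_1,\dots,Z_r$. The group $\hG$ acts on the product $\Pi$ of all their copies. Choose a connected $\hG$-invariant cocompact subgraph of $\Pi$ whose vertex set $A$ maps onto the vertex set of each factor.

All factors are untwisted, so $\mu(A,A,A)$ lies in a bounded neighborhood of $A$. In a finite-dimensional $\cat$ cube complex, the median subalgebra generated by such a set is at finite Hausdorff distance from it (\cite{Fio}, Proposition~4.1). This subalgebra is also connected, since $\mu$ is $1$-Lipschitz in each variable. It is therefore the vertex set of a $\cat$ cube complex $Z$, whose hyperplanes are the traces of those of $\Pi$. The action of $G$ on $Z$ is free, cocompact and untwisted, and extends to $\hG$. The projections of $Z$ to the factors are collapses, so $Z$ is the required upper bound.

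Finally, the stabilizer of a vertex $Z$ of $\mathcal Q_\Gamma$ is finite, because it is induced by automorphisms of the finite complex $Z/G$. So $K_\Gamma\subseteq\mathcal Q_\Gamma$ is an inclusion of classifying spaces for proper actions. By the equivariant Whitehead theorem, it is the inclusion of an equivariant deformation retract. Cocompactness of $K_\Gamma$ is proved in \cite{CSV}.
\end{proof}

\section{Twists}

We recall the points of $\mathcal O_\Gamma$ from \cite{BCV}, in the form given in \cite{Bre}, Section~2. Consider a spatial cube complex, that is, the quotient of a cospatial action. For each hyperplane $H$, let $v_H$ be a vertex whose link is the type of $H$. A compatible choice of Euclidean parallelotope metrics on the cubes is \emph{allowable} if the following hold.
\begin{itemize}
\item[(i)] Each maximal cube has an orthonormal frame, indexed by its hyperplanes, in which the matrix of its edges is triangular. The edge dual to $H$ has a non-zero component along $K\neq H$ only if $\st(v_H)\subseteq\st(v_K)$.
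\item[(ii)] For $w$ twist-dominant, the coherently oriented edges dual to hyperplanes of type $\lk(w)$ all make the same angle with the edges dual to a given transverse hyperplane.
\end{itemize}
Allowable metrics are locally $\cat$ (\cite{BCV}, Section~5). A point of $\mathcal O_\Gamma$ is such a metric space with an arbitrary marking, up to marking-preserving isometry.

\begin{thm}\label{twisted}
Every finite subgroup of $\out(G)$ fixes a point of $\mathcal O_\Gamma$. Every group containing $G$ as a normal subgroup of finite index acts properly and cocompactly on a $\cat$ space.
\end{thm}
\begin{proof}
Let $\hG$ contain $G$ as a normal subgroup of finite index. By Lemma~\ref{extension}, it suffices to construct an isometric action of $\hG$ on a length space $X$ such that $G$ acts freely and $X/G$ is a spatial cube complex with an allowable metric. We work in the twisted setting, on a Cayley graph $\Omega$ of $\hG$, with a fixed weight and a base vertex $z$.

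First, $\hG$ preserves orthogonality, because distinct $P,Q\in\PP$ are now orthogonal if and only if $C(P)\subseteq Q$. Indeed, $C(P)$ contains the poles of $P$. Conversely, if a pole $c$ of $Q$ is in $P$, then $C(P)\subseteq C(c)$. This settles the case $Q=C(c)$. If $Q=c^\perp$, it remains to exclude $c\in C(P)$. That would give $C(a)\subseteq C(c)$ for a pole $a$ of $P$, making $c$ twist-dominant.

\medskip
\emph{Step 1: the space $X$.} Let $I$ consist of the thin \emph{walls} $\{h,h^*\}$ over link subgroups, together with the star subgroups. Each $i\in I$ has an associated subgroup $P_i\in\PP$, and we call two indices orthogonal when their subgroups are. For a wall $i$, let $E_i$ be a unit segment whose endpoints are the two sides, and let $x_i\colon\Omega\to E_i$ be the obvious map.

For a star subgroup $N$, the coboundaries of thin $N$-functions span a real vector space, finite-dimensional by Lemma~\ref{finite}. The normalizer of $N$ in $\hG$ acts on it through a finite group. Choose an invariant complement $W_N$ to the kernel of the class map and an invariant inner product on $W_N$, equivariantly in $N$. Let $E_N$ be the dual Euclidean space, and define $x_N(y)\in E_N$ by $df\mapsto f(y)-f(z)$. Then $\hG$ acts by isometries $E_i\to E_{gi}$, and $(x_i)_{i\in I}$ is equivariant.

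Call two indices \emph{opposed} if they are distinct and not orthogonal. For opposed $i,j$, Proposition~\ref{nested} gives points $p_{ij}\in E_i$ and $p_{ji}\in E_j$ such that every vertex $y$ satisfies
\[x_i(y)=p_{ij}\quad\text{or}\quad x_j(y)=p_{ji}.\]
(If $j$ is a star subgroup, it is not contained in $P_i$, so the value $f(P_j)$ in that proposition serves for all thin $P_j$-functions at once.) These points are unique: a second choice would make one coordinate constant, or make $x_i$ and $x_j$ define the same wall.

Let $E$ be the set of $\xi\in\prod_iE_i$ with $\xi_i=x_i(z)$ for all but finitely many $i$. Put
\[X=\{\xi\in E\mid\xi_i=p_{ij}\text{ or }\xi_j=p_{ji}\text{ for all opposed }i,j\}.\]
The group $\hG$ acts on $X$, preserving the $\ell^2$ metric and hence the induced length metric.

\medskip
\emph{Step 2: new coordinates.} For a star subgroup $N$, write $i\prec N$ if $i$ is orthogonal to $N$ and $P_i\subseteq N$. This relation is transitive. Each $i$ precedes finitely many $N$, since the poles of such an $N$ are central letters of $P_i$.

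Let $N=A_\Lambda$ and $U=\{u\in V\mid\st(u)\subsetneq\Lambda\}$. Let $(d\phi_w)_{w\in V_\Lambda}$ be the basis of $W_N$ whose classes form the standard basis. By \eqref{shift}, $\rho_{\phi_w}$ vanishes on the generators of $N$ outside $V_\Lambda\cup U$.

For $u\in U$, the subgroup $P_u$ is orthogonal to $N$, and $\Norm(P_u)\subseteq N$. Consider linear combinations $f$ of coordinates of the $x_i$ with $P_i=P_u$. Their classes fill $\RR^{V_{\Lambda(u)}}$. By Lemma~\ref{class}, $\rho_{\Ind^Nf}$ equals $[f]$ on $V_{\Lambda(u)}$, and vanishes on each generator $u'$ of $N$ unless $\lk(u')\subseteq\Lambda(u)$. The latter inclusion implies $u'\in U$. It is the usual domination preorder $\lk(u')\subseteq\st(u)$, whose equivalence classes are the sets $V_{\Lambda(u)}$.

This triangularity lets us subtract from $\phi_w$ a sum of functions $\Ind^Nf$ so as to obtain an $N$-function $y_w$ for which $\rho_{y_w}$ is the exponent sum of $w$. When $P_u$ is a link subgroup, we take $f=\sum_h\gen{\alpha,[h]}1_h$, with one term for each $\Norm(P_u)$-orbit of thin walls over $P_u$. This can realize any class for a suitable vector $\alpha$, since the $[h]$ span. With this choice, \emph{the coefficient of a wall $i\prec N$ in $y_w$ depends only on its type and class}.

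Translating by $G$, we get for each twist-dominant letter $a$ a $C(a)$-function $y_a$, defined up to a constant. It is $a^\perp$-invariant and satisfies $y_a(ax)=y_a(x)+1$. Replace each coordinate $x_N$ by $(y_a)_{a\text{ pole of }N}$, and keep the wall coordinates. The new $N$-coordinate is an invertible affine function of $x_N$, plus an affine function of the $x_i$ with $i\prec N$. The same formulas define a $G$-equivariant affine bijection $\Psi$ from $E$ to the corresponding restricted product $E'$.

\medskip
\emph{Step 3: $\Psi$ preserves the form of the equations.} Let $i\prec N$, and let $j$ be opposed to $N$. Then $j$ is opposed to $i$: we have $j\neq i$, and a pole of $P_j$ in $P_i$ would lie in $N$. Moreover $p_{ji}=p_{jN}$. Otherwise, every vertex would satisfy $x_i=p_{ij}$ or $x_N=p_{Nj}$. But a pole $w$ of $N$ translates $x_N$ non-trivially and preserves $x_i$, since $w\in P_i$ has zero shift on $P_i$-functions by \eqref{shift} and Lemma~\ref{ends}(2). Applying powers of $w$ to a vertex with $x_i\neq p_{ij}$ gives a contradiction.

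Put $J(i)=\{i\}\cup\{i'\mid i'\prec i\}$. For opposed $i,j$, it follows that all $i'\in J(i)$ and $j'\in J(j)$ are opposed, with $p_{i'j'}=p_{i'j}$. So $X$ is equally defined by the conditions, for opposed $i,j$,
\[\xi|_{J(i)}=(p_{i'j})_{i'\in J(i)}\quad\text{or}\quad\xi|_{J(j)}=(p_{j'i})_{j'\in J(j)}.\]
The tuple $(p_{i'j})_{i'}$ consists of the coordinates of any vertex $y$ with $x_j(y)\neq p_{ji}$. Now $\Psi$ restricts to a bijection on each block $J(i)$ of coordinates. Hence $\Psi(X)\subseteq E'$ is defined by the conditions ``$\xi_i=p'_{ij}$ or $\xi_j=p'_{ji}$'' for opposed $i,j$, where $p'_{ij}$ is the new $i$-coordinate of such a vertex $y$.

\medskip
\emph{Step 4: the cubical structure.} The values of $y_a$ form a discrete $1$-periodic subset of $\RR$, at which we subdivide the line. Each side of $y_a$ is a cut over $a^\perp$, with class $\pm1$ in $\RR^{V_L}=\RR$, where $L$ is the type of $a^\perp$. Let $\TT$ consist of these cuts and the thin cuts over link subgroups.

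Two members of $\TT$ over non-orthogonal subgroups, in the untwisted sense, either come from the same coordinate or come from opposed indices. In both cases they are nested. So $Z=Z_\TT$ is admissible by Lemma~\ref{dual}.

The complex $Z$ sits in $E'$ as the subcomplex avoiding the open quadrants that correspond to empty corners. Take two real coordinates from opposed indices $i,j$. Their empty corners are those formed by a side missing the value given by $p'_{ij}$ and a side missing the value given by $p'_{ji}$. Avoiding all these quadrants means that one of the two coordinates takes its distinguished value. By Step~3, $Z=\Psi(X)$. Thus $X$ is $G$-equivariantly homeomorphic to $Z$, and each cube becomes a Euclidean parallelotope.

Along an edge of $Z$ coming from the index $i$, only $x_i$ and the $x_N$ with $i\prec N$ vary. Let $N$ be one of these star subgroups, or $N=i$. The poles of all hyperplanes of a maximal cube containing this edge lie in $N$. So, by maximality, the cube contains a direction $y_a$ for each pole $a$ of $N$. Its tangent space is therefore an orthogonal sum of factors $E_j$, and the Gram--Schmidt process inside each $E_N$ gives (i). All edges along which a given $y_a$ increases have positively proportional displacement vectors, which gives (ii).

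Finally, consider adjacent hyperplanes of $Z$ projecting to a redundant pair. If they come from one coordinate $y_a$, their dual edges have proportional displacements. If they are thin walls, they have the same type and class. By the choice made in Step~2, their dual edges then have unit height and the same component along the common face. In both cases adjacent parallelotopes merge into one, and (i) and (ii) persist. So $X/G$ is isometric to $\overline Z/G$ with an allowable metric. By Theorem~\ref{intrinsic}, this is a point of $\mathcal O_\Gamma$, and it is fixed by the image of $\hG$ in $\out(G)$.
\end{proof}

\end{document}
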